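# Periodic solutions of the cubic wave equation with large forcing and irrational period

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for almost every period, the cubic string with fixed ends has infinitely many periodic solutions under any periodic force of positive Sobolev regularity. No smallness or symmetry is required of the force. The solutions are continuous for every value of the mass, including zero. For a smooth force and almost every mass, they are smooth.

## 1. Introduction

Normalize time so that the period $T=2\pi/\omega$ becomes $2\pi$. The forced linear string $\omega^2u_{tt}-u_{xx}=f(t,x)$ then has the formal periodic solution
$$\sum_{l,j}\frac{f_{l,j}}{j^2-\omega^2l^2}\,e^{\mathrm i(lt+jx)}.$$
For rational $\omega$ the nonzero denominators stay away from zero. For almost every $\omega$ they accumulate at zero. The same distinction governs the nonlinear problem
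$$\omega^2u_{tt}-u_{xx}+\sigma u+\lambda u^3=f(t,x),\qquad u(t,0)=u(t,\pi)=0,\qquad u(t+2\pi,x)=u(t,x),\tag{1.1}$$
where $\sigma\in\mathbb R$ and $\lambda=\pm1$. This is the continuum analogue of a chain of forced Duffing oscillators.

For rational $\omega$ there is a global theory. Rabinowitz [14] constructed free vibrations by variational methods; see also [8]. Tanaka [15] obtained infinitely many weak solutions of (1.1), with $\omega=1$ and $\sigma=0$, for forces of any size. Removing the restriction to rational periods is a long-standing problem; see the survey of Brezis [7].

For typical irrational $\omega$, the results known to us are perturbative. Weakly nonlinear forced strings were treated by Plotnikov–Yungerman [13] and Baldi–Berti [1], and for certain badly approximable periods by McKenna [11]. Small free vibrations were constructed by Craig–Wayne [9], Bambusi–Paleari [2] and Berti–Bolle [3, 4]. To our knowledge, for a general large $f$ and a typical $\omega$, even the existence of one weak solution of (1.1) has remained open.

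The obstacle is that the numbers $\omega^2l^2-j^2$ are then dense in $\mathbb R$. Variational methods lose compactness, while a large force leaves no approximate solution from which to start a Newton scheme.

For ordinary differential equations there is a way around the size of the force. Dieckerhoff–Zehnder [10] observed that at large amplitude a Duffing oscillator is so fast that any given force is relatively small. Yuan, Chen and Li [17] combined this observation with small divisors. They turn a relatively small perturbation into a truly small one, and then apply a KAM theorem whose constants deteriorate more slowly than the error improves.

We carry this idea over to (1.1). Let $\langle\cdot\rangle$ denote the mean value. If $w$ is a rapidly oscillating standing wave, then $(v+w)^3$ averages to $v^3+3\langle w^2\rangle v$. Fast waves therefore give the slow part $v$ an effective mass $m$, and the force is relatively small when $m$ is large. We first solve the problem with an artificial large mass. We then replace that mass, a little at a time, by actual standing waves. Adding a wave of frequency $L$ creates an error $L^{-c}$, whereas the small divisors cost only $L^{o(1)}$.

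To state the results, extend all functions oddly in $x$ to $\mathbb T^2=\mathbb R^2/(2\pi\mathbb Z)^2$. A *continuous solution* of (1.1) is a real function $u\in C(\mathbb T^2)$, odd in $x$, that satisfies the equation in the sense of distributions. The letters $C,c$ denote positive constants that may change from line to line. We impose two conditions on $\omega>0$.

* **(D1)** For every $\varepsilon>0$ there is $c_\varepsilon>0$ such that $|\omega l-j|\ge c_\varepsilon|l|^{-1-\varepsilon}$ for all integers $l\ne0$ and $j$.
* **(D2)** The numbers $\omega^2l^2-j^2$, $(l,j)\in\mathbb Z^2$, accumulate at $0$ from both sides.

**Theorem 1.1.** *Let $\omega$ satisfy (D1) and (D2). Let $f\in H^s(\mathbb T^2)$, for some $s>0$, be real and odd in $x$. Then for $\lambda=\pm1$ and every $\sigma\in\mathbb R$, problem (1.1) has a sequence of continuous solutions whose $L^2$ norms tend to infinity.*

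Stopping the construction after finitely many waves gives regular solutions.

**Theorem 1.2.** *Let $\omega,f,\lambda$ be as above. For almost every $\sigma\in\mathbb R$, the solutions in Theorem 1.1 can be chosen so that their Fourier coefficients satisfy $\sum_n|n|^r|u_n|<\infty$ for all $r<s$. In particular they are classical if $s>2$. If $f\in C^\infty(\mathbb T^2)$, they can be chosen in $C^\infty(\mathbb T^2)$.*

**Remark 1.** Conditions (D1) and (D2) do not involve $f$ or $\sigma$, and they hold for almost every $\omega$. For (D1) this is the Borel–Cantelli lemma. For (D2), let $j_i/l_i$ be the convergents of $\omega$ and $a_i$ its partial quotients. The number $\omega^2l_i^2-j_i^2$ has sign $(-1)^i$ and modulus $O(1/a_{i+1})$. So (D2) holds when both $(a_{2i})$ and $(a_{2i+1})$ are unbounded, which is true almost everywhere. An explicit example satisfying both conditions is $\omega=e$.

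**Remark 2.** The odd extension of any $f\in C^1(\mathbb T\times[0,\pi])$ lies in $H^s$ for $s<1/2$. Thus Theorem 1.1 needs no compatibility condition at the ends of the string. For example, $u_{tt}-u_{xx}+u^3=A\cos\omega t$ has infinitely many continuous $2\pi/\omega$-periodic solutions for almost every $\omega$ and all $A\in\mathbb R$.

**Remark 3.** For a prescribed mass, such as $\sigma=0$, we claim no regularity beyond continuity. Liouville and badly approximable frequencies are not covered, and the proof uses that the nonlinearity is cubic.

**Remark 4.** Several tools are borrowed. The Wick ordering and the weights adapted to the dispersion relation follow Bourgain [5, 6]. The form of the standing waves is that of [2, 3]. Step 4 in Section 3 is an eigenvalue variation argument of Wegner's type [16]. Berti–Bolle [4] used monotonicity in a parameter to place critical points in a Cantor set. Removing a defect by faster and faster oscillations goes back to Nash [12].

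## 2. Normal Form

For $n=(l,j)\in\mathbb Z^2$ put
$$|n|=\max(|l|,|j|),\qquad \xi_\pm(n)=\omega l\pm j,\qquad Q(n)=\lambda\,\xi_+(n)\xi_-(n).$$
We also write $Q$ for the corresponding Fourier multiplier. Functions odd in $x$ have their frequencies in $\mathcal Z=\{(l,j):j\neq0\}$. Multiply (1.1) by $\lambda$ and rename $\lambda\sigma,\lambda f$ as $\sigma,f$. The equation becomes
$$(\sigma-Q)u+u^3=f.\tag{2.1}$$

Define
$$N(u,v,w)=uvw-\langle uv\rangle w-\langle uw\rangle v-\langle vw\rangle u,\qquad N(u)=N(u,u,u).$$
We study the normal form
$$(m-Q)u+N(u)=f\tag{2.2}$$
with $m$ as a parameter. A solution of (2.2) solves (2.1) with $\sigma=m-3\langle u^2\rangle$.

In Fourier variables,
$$N(u,v,w)_n=\sum_{n_1+n_2+n_3=n}\nu(n_1,n_2,n_3)\,u_{n_1}v_{n_2}w_{n_3},\qquad \nu=1-\#\{a<b:\ n_a+n_b=0\}.$$
Hence $|\nu|\le2$, and
$$\nu(n_1,n_2,n_3)=0\quad\text{if exactly one of the three pairs has sum zero.}\tag{2.3}$$

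By (D1), for $0<\varepsilon\le1$ there are constants $C_\varepsilon\ge2+1/\varepsilon$ with $|\xi_\pm(n)|\ge C_\varepsilon^{-1}|n|^{-1-\varepsilon}$ for $n\ne0$. For $R\ge1$ set $\psi(R)=\inf_\varepsilon C_\varepsilon R^\varepsilon$, and write $\psi_n=\psi(|n|)$. The function $\log\psi$ is positive, nondecreasing and concave in $\log R$. We have
$$\max(2,\log R)\le\psi(R)=R^{o(1)},\qquad \psi(RR')\le\psi(R)\psi(R'),\qquad |\xi_\pm(n)|\ge\frac1{|n|\psi_n}.\tag{2.4}$$

Let $m_0$ be a large number, to be chosen in Lemma 2.3, and put
$$q_n=1+|Q(n)-m_0|.$$
Until that choice is made, constants are independent of $m_0$.

**Lemma 2.1.** *(i) We have*
$$\sum_{0<|n|\le R}\frac1{1+|Q(n)|}\le C\psi(R)^3,\qquad \sum_{n\ne0}\frac{\psi_n^{-4}}{1+|Q(n)|}<\infty.$$

*(ii) If $|n|\ge m_0^2$ and $0<|n-n'|\le|n|^{1/4}$, then $q_nq_{n'}\ge|n|^{1/2}$.*

*Proof.* (i) Consider the sites with $R\le|n|<2R$ and $|\xi_+(n)|\ge|\xi_-(n)|$; the others are symmetric. For these sites $|\xi_+(n)|\ge cR$. By (2.4), the numbers $\xi_-(n)$ are $c/(R\psi(R))$-separated. Their contribution to the first sum is therefore at most
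$$C\sum_{0\le i\le CR^2}\frac1{1+i/\psi(R)}\le C\psi(R)^2.$$
Both claims follow by summing over dyadic $R$, since $\psi(2^i)\ge c(1+i)$.

(ii) We may assume $|\xi_+(n)|\ge c|n|$, and then also $|\xi_+(n')|\ge c|n|$. If $q_n,q_{n'}<|n|^{1/2}$, then $|Q(n)|,|Q(n')|\le2|n|^{1/2}$. This gives $|\xi_-(n-n')|\le C|n|^{-1/2}$. But (2.4) gives $|\xi_-(n-n')|\ge|n|^{-1/4}/\psi_n$, a contradiction for large $m_0$. ∎

Let
$$\mathcal G=\{m\in\mathbb R:\ |m-Q(n)|\ge\gamma\psi_n^{-4}\ \text{ for all }n\in\mathcal Z\},\qquad 0<\gamma\le1.$$
This set is closed. For $R\ge1$, only sites with $|Q(n)|\le3R$ remove points from $[R,2R]$. By Lemma 2.1(i) they remove measure at most $C\gamma R$. Fix $\gamma$ so that this is at most $R/2$.

Take a smooth function $\chi$ that vanishes on $[-\frac14,\frac14]$ and equals $1$ outside $[-\frac12,\frac12]$. For $|m-m_0|\le1$ define the multiplier
$$G_m(n)=\frac{\chi\big(\gamma^{-1}\psi_n^4(m-Q(n))\big)}{m-Q(n)}\quad(n\in\mathcal Z),\qquad G_m(n)=0\quad(n\notin\mathcal Z).$$
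For $m\in\mathcal G$ it inverts $m-Q$ on $\mathcal Z$. Treating $q_n\ge4$ and $q_n<4$ separately gives
$$|\partial_m^aG_m(n)|\le C\psi_n^{4+4a}q_n^{-1},\qquad 0\le a\le3.\tag{2.5}$$

Let $X$ be the Banach space of real functions, odd in $x$, with finite norm
$$\|u\|=\sum_{n\in\mathcal Z}W_n|u_n|,\qquad W_n=\psi_n^{68}q_n^{1/2}.$$
This norm dominates the supremum norm. Our estimates are made termwise, so they also apply to summands that are not themselves odd.

**Lemma 2.2.** *If $n=n_1+n_2+n_3$, all four sites lie in $\mathcal Z$, and $|n_1|\ge|n_2|\ge|n_3|$, then*
$$|\nu|\,W_n\,|\partial_m^aG_m(n)|\le C\psi(m_0)^{34}\,\psi_{n_1}^{-1}\,W_{n_1}W_{n_2}W_{n_3},\qquad 0\le a\le3.\tag{2.6}$$
*Thus $G_mN$ is a trilinear map on $X$ of norm at most $C\psi(m_0)^{34}$, and it is $C^3$ in $m$.*

*Proof.* Since $|n|\le3|n_1|$, the left side of (2.6) divided by $W_{n_1}W_{n_2}W_{n_3}$ is at most
$$C|\nu|\,\psi_{n_1}^{16}\,\psi_{n_2}^{-68}\,(q_nq_{n_1})^{-1/2}.$$
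If $|n_1|\le m_0^2$, use $\psi_{n_1}\le\psi(m_0)^2$. If $2|n_2|>|n_1|^{1/4}$, use $\psi_{n_1}\le C\psi_{n_2}^4$. In the remaining case, $\nu\ne0$ forces $n\ne n_1$ by (2.3). Lemma 2.1(ii) then gives the bound $C\psi_{n_1}^{16}|n_1|^{-1/4}\le C\psi_{n_1}^{-1}$. This proves (2.6).

Because $\psi_{n_1}^{-1}\to0$, the finite truncations of $G_mN$ converge in norm together with three derivatives in $m$. ∎

The next lemma says that the force is relatively small at large mass.

**Lemma 2.3.** *There are arbitrarily large density points $m_0$ of $\mathcal G$ with the following property. For $|m-m_0|<1$, the equation*
$$u+G_m(N(u)-f)=0$$
*has a solution $u_0(m)\in X$ with $\|u_0(m)\|\le\frac12$. It is $C^3$ in $m$, and the linearization at $u_0(m)$ is invertible on $X$.*

*Proof.* Put $S(m)=\sum_n\psi_n^{72}|f_n|(1+|Q(n)-m|)^{-1/2}$ and $\vartheta=\frac12\min(s,1)$. The average of $S$ over $[R,2R]$ is at most
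$$C\sum_n\psi_n^{72}|f_n|\,(R+|Q(n)|)^{-1/2}.$$
We have $R+|Q(n)|\ge cR^\vartheta|n|^{-2\vartheta}(1+|Q(n)|)$. By Cauchy–Schwarz and Lemma 2.1(i), the average is at most $CR^{-\vartheta/2}\|f\|_{H^s}$. Since $\mathcal G$ fills at least half of $[R,2R]$, it has a density point $m_0$ there with $S(m_0)\le Cm_0^{-\vartheta/2}$.

By (2.5), $\|G_mf\|\le Cm_0^{-\vartheta/2}$ for $|m-m_0|<1$. On a ball of radius $Cm_0^{-\vartheta/2}$, the map $u\mapsto G_m(f-N(u))$ has Lipschitz constant at most $C\psi(m_0)^{34}m_0^{-\vartheta}$. This tends to zero, so the map is a contraction for large $m_0$, and the linearization is invertible. The same use of Cauchy–Schwarz shows that $m\mapsto G_mf\in X$ is $C^3$. Hence so is the fixed point. ∎

From now on we fix such an $m_0$, and constants may depend on it.

**Lemma 2.4.** *Suppose $u\in X$ and $u+G_m(N(u)-f)=z$, where $z$ is a trigonometric polynomial. If $f\in H^{s'}$ and $0\le r<s'$, then $\sum|n|^rW_n|u_n|<\infty$. The bound is uniform when $\|u\|$, $\|z\|$ and the degree of $z$ are bounded.*

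*Proof.* Let $S_A(u)=\sum\min(|n|,A)^rW_n|u_n|$, which is finite. By Cauchy–Schwarz, $S_A(G_mf+z)$ is bounded independently of $A$. By (2.6),
$$S_A(G_mN(u))\le C_r\|u\|^2\sum_n\min(|n|,A)^r\psi_n^{-1}W_n|u_n|\le\tfrac12S_A(u)+C',$$
where $C'$ is independent of $A$ because $\psi_n\to\infty$. Absorb the first term and let $A\to\infty$. ∎

To estimate linear operators on $X$ we use the factor $\Theta(n,n')=W_n|G_m(n)|/W_{n'}$. It satisfies
$$\Theta(n,n')\le C\psi_n^{72}(q_nq_{n'})^{-1/2},\tag{2.7}$$
$$\Theta(n,n')\le C|n'|^{-1/5}\qquad\text{if }0<|n-n'|\le|n'|^{1/4},\tag{2.8}$$
$$\Theta(n,n')\le C\psi(|n-n'|)^{288}\qquad\text{if }n\ne n'.\tag{2.9}$$
The first bound follows from (2.5), and the second from the first and Lemma 2.1(ii). For the third, either (2.8) applies, or $|n|\le2|n-n'|^4$ and (2.7) applies.

## 3. Extension of a family of solutions

We first describe the profile of the waves to be added. In the next lemma, $N$ and $\langle\cdot\rangle$ act on functions of one angle $\theta$.

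**Lemma 3.1.** *There is $\delta_0\in(0,1)$ such that, for $|d-m_0|\le2$ and $0<\delta:=m-d<\delta_0$, the equation*
$$d\,y''+my+N(y)=0\tag{3.1}$$
*has a real, even, $2\pi$-periodic solution $y(\theta;m,d)$, analytic in $(m,d)$, with the following properties.*

1. *Only odd harmonics occur in $y$. Moreover $\langle y\cos\theta\rangle>0$ and $\sum_\alpha e^{|\alpha|}|y_\alpha|\le C\sqrt\delta$.*
2. *The function $\mu(m,d)=6\langle y^2\rangle$ satisfies $3\le\partial_m\mu\le5$ and $3\delta\le\mu\le5\delta$.*
3. *The function $V=3(y^2-\langle y^2\rangle)$ satisfies $V=O(\delta)$ and $\partial_mV=2\cos2\theta+O(\delta)$, uniformly in $\theta$.*
4. *The operator*
$$\zeta\mapsto d\zeta''+(m+V)\zeta-6\langle y\zeta\rangle y+2\langle\zeta\sin\theta\rangle\sin\theta,\tag{3.2}$$
*compressed to the $2\pi$-periodic functions of mean zero, has a bounded inverse in $L^2$.*

*Proof.* Write $y=\sqrt b\,(\cos\theta+z)$, where $z$ is a cosine series in the harmonics $3,5,\dots$ with $\sum\alpha^2e^{|\alpha|}|z_\alpha|<\infty$. Then (3.1) reads
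$$\delta\cos\theta+dz''+mz+bN(\cos\theta+z)=0.$$
At $\delta=0$ it has the solution $(z,b)=(0,0)$. Since $N(\cos\theta)=-\frac34\cos\theta+\frac14\cos3\theta$, its derivative in $(z,b)$ is invertible there. The analytic implicit function theorem gives $z=O(\delta)$ and $b=\frac43\delta+O(\delta^2)$. This proves 1–3.

The operator (3.2) is self-adjoint and preserves parity. At $\delta=0$ it is invertible on odd functions, and on even functions its kernel is spanned by $\cos\theta$. By first-order perturbation theory, this simple eigenvalue moves to $\delta-\frac94b+O(\delta^2)=-2\delta+O(\delta^2)\ne0$. This proves 4. ∎

We decrease $\delta_0$ once more in Step 4 below, in a way that depends only on $\omega$ and $m_0$. Put
$$J(m,d)=\langle y(dy''+my)\rangle+\tfrac12\langle yN(y)\rangle .$$
By (3.1), $y$ is a critical point of the right side. Hence $\partial_mJ=\langle y^2\rangle=\mu/6$.

Each wave has a phase, which we fix provisionally by a penalty term. For $p=(l,j)$ with $l,j>0$, let
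$$e_p(\varphi)=\sin(lt+jx+\varphi)-\sin(lt-jx+\varphi),\qquad e_p'=\partial_\varphi e_p .$$
Given sites $p_1,\dots,p_k$ and $\varphi\in\mathbb T^k$, write $e_i=e_{p_i}(\varphi_i)$ and $\Pi_\varphi u=\sum_i\langle ue_i\rangle e_i$.

A **family of order $k$** consists of such sites, a compact set $M\subset\mathcal G$, an open set $O$ with $M\subset O\subset(m_0-1,m_0+1)$, and a $C^3$ map $u:O\times\mathbb T^k\to X$ such that:

* **(F1)** $u+G_m(N(u)+\Pi_\varphi u-f)=0$;
* **(F2)** the linearization of this equation at $u$ is invertible on $X$;
* **(F3)** $\langle ue_i'\rangle\ne0$ for $i=1,\dots,k$.

Lemma 2.3 gives a family of order $0$, with any compact $M\subset\mathcal G\cap(m_0-1,m_0+1)$.

Consider the following continuous polynomial on $X$:
$$\Phi_{m,\varphi}(v)=\tfrac12\langle v(m-Q)v\rangle+\tfrac14\langle vN(v)\rangle+\tfrac12\langle v\,\Pi_\varphi v\rangle-\langle fv\rangle-\frac{m^2}{12}.$$
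To a family we attach the functions
$$F(m,\varphi)=\Phi_{m,\varphi}(u(m,\varphi)),\qquad \kappa(m,\varphi)=m-3\langle u(m,\varphi)^2\rangle .$$
For $m\in M$, condition (F1) says that $u$ is a critical point of $\Phi_{m,\varphi}$. Therefore
$$\partial_mF=-\kappa/6,\qquad \partial_{\varphi_i}F=\langle ue_i\rangle\langle ue_i'\rangle\qquad(m\in M).\tag{3.3}$$
By (F3), the penalty vanishes at every critical point in $\varphi$. In particular:

> **(S)** If $m\in M$ and $\varphi$ minimizes $F(m,\cdot)$, then $u(m,\varphi)$ solves (2.1) with $\sigma=\kappa(m,\varphi)$.

**Lemma 3.2 (Iterative Lemma).** *Let a family of order $k$ be given. Suppose that $M$ lies in the interior of a compact interval $I\subset(d,d+\delta_0)\cap(m_0-1,m_0+1)$. For every $\varepsilon>0$ there is a family $u^+$ of order $k+1$, with set $M^+\subset M$ and functions $F^+,\kappa^+$, such that:*

1. $\operatorname{Leb}(M\setminus M^+)<\varepsilon$.
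2. *$\|u^+-u\|_\infty\le C\sqrt{m-d}$ on $M^+\times\mathbb T^{k+1}$, where $C$ depends only on $m_0$.*
3. *In a neighbourhood of $M^+\times\mathbb T^{k+1}$,*
$$F^+(m,\varphi,\varphi_{k+1})=F(m,\varphi)+J(m,d)+E(m,\varphi,\varphi_{k+1}),$$
*where $E\in C^2(I\times\mathbb T^{k+1})$ and $|\partial_m^aE|<\varepsilon$ for $a=0,1,2$.*

*Consequently $|\kappa^+-\kappa+\mu(m,d)|<6\varepsilon$ for $m\in M^+$.*

It is essential that $\delta_0$ does not depend on the given family.

*Proof.* By (D2) there are sites $p'$ with positive coordinates and $0<Q(p')\to0$. The sites $p=\lfloor\sqrt{d/Q(p')}\rfloor\,p'$ then satisfy $Q(p)\to d$ and $L:=|p|\to\infty$. We take $p_{k+1}=p=(l,j)$ far along this sequence, and put $\bar p=(l,-j)$. Then $l,j\asymp L$, and
$$\xi_+(p)=\xi_-(\bar p)\asymp L,\qquad \xi_-(p)=\xi_+(\bar p)=O(1/L).$$

Call a quantity *moderate* if it is $O(\psi(L)^C)$, and *negligible* if it is $O(L^{-c})$. The constants may depend on the given family and on $I,d$. The bounds are uniform in the phases, and in $m$ over a fixed compact neighbourhood of $M$ in $O\cap I$. By (2.4), a moderate quantity times a negligible one is negligible.

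Let $y=y(\cdot\,;m,Q(p))$, $\theta_\pm=lt\pm jx+\varphi_{k+1}$, and
$$w_\pm=\pm y(\theta_\pm),\qquad w=w_++w_-,\qquad V_\pm=V(\theta_\pm),\qquad e=e_{k+1}=\sin\theta_+-\sin\theta_- .$$
Then $w\in X$, $\langle we\rangle=0$, and $\langle we'\rangle=2\langle y\cos\theta\rangle$ is bounded below by a positive constant. The norms of $w_\pm$ and of their first three $m$-derivatives are moderate. We seek a zero near $u+w$ of
$$\mathcal E(v)=v+G_m\big(N(v)+\Pi_\varphi v+\langle ve\rangle e-f\big).$$

Put $\Lambda=L^{1/100}$ and, with $\alpha$ an integer,
$$A_0=\{n\in\mathcal Z:|n|\le\Lambda\},\qquad A_+=\{\alpha p:0<|\alpha|\le\Lambda\},\qquad A_-=\{\alpha\bar p:0<|\alpha|\le\Lambda\}.$$
By Lemmas 2.4 and 3.1, truncating $u,w_+,w_-$ to $A_0,A_+,A_-$ respectively changes them negligibly in norm.

Call a pair $(n,n')$ *remote* if $0<|n-n'|\le2\Lambda L$ and
$$\max(q_n,q_{n'})\ge L^{1/4}\quad\text{or}\quad\max(|n|,|n'|)>L^5 .$$
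On remote pairs $\Theta$ is negligible. This follows from (2.8) if $|n'|\ge L^5/2$, and from (2.7) otherwise. So if a matrix is supported on remote pairs and its columns are bounded in $\ell^1$, then $G_m$ times that matrix has negligible norm.

**Step 1. Different waves decouple.** Let $n_1,n_2$ belong to two different sets among $A_0,A_+,A_-$, and let $n=n'+n_1+n_2$. We claim that $(n,n')$ is remote whenever $\nu(n_1,n_2,n')\ne0$.

By symmetry, assume $n_1\in A_+$ and $n_2\in A_0\cup A_-$. Then
$$|\xi_+(n_1)|\ge cL,\qquad|\xi_-(n_1)|\le C\Lambda/L,\qquad|\xi_+(n_2)|\le C\Lambda,\qquad|\xi_-(n_2)|\ge2\Lambda^{-2}.$$
Suppose $q_n,q_{n'}<L^{1/4}$. At least one of $|\xi_+(n)|$, $|\xi_+(n')|$ exceeds $cL$.

If it is the first, then $|\xi_-(n)|\le CL^{-3/4}$. The site $r=n-n_1=n'+n_2$ therefore satisfies $|\xi_-(r)|\le CL^{-3/4}$. Hence $|\xi_-(n')|\ge\Lambda^{-2}$, so $|\xi_+(n')|\le CL^{1/4}\Lambda^2$ and $|r|\le L^{1/3}$. By (2.4) this forces $r=0$, that is, $n'+n_2=0$.

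If it is the second, the same argument applied to $(-n',-n)$ gives $n'+n_1=0$. Since $n_1\ne\pm n_2$, in both cases $\nu=0$ by (2.3). This proves the claim.

Together with Lemma 2.2, the claim shows that the operators
$$G_mN(u,w_+,\cdot),\qquad G_mN(u,w_-,\cdot),\qquad G_mN(w_+,w_-,\cdot)\tag{3.4}$$
have negligible norm.

For large $L$, the cutoff in $G_m$ equals $1$ at all odd multiples of $p$ and $\bar p$. So (3.1) gives $w+G_m(N(w_+)+N(w_-))=0$. Also $\Pi_\varphi w=0$, and $\langle ue\rangle$ is negligible. Using (F1) and (3.4), we conclude that
$$\|\mathcal E(u+w)\|\ \text{ is negligible.}\tag{3.5}$$

**Step 2. The linearization factors.** By (3.4), $\mathcal E'(u+w)=1+T_0+T_1$ up to a negligible operator, where
$$T_0h=G_m\big(3N(u,u,h)+\Pi_\varphi h\big),$$
$$T_1h=G_m\Big((V_++V_-)h-6\sum_\pm\langle w_\pm h\rangle w_\pm+\langle he\rangle e\Big).$$
The norm of $T_0$ is bounded, and that of $T_1$ is moderate. Let $P$ be the projection onto the frequencies in $A_0$.

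The operator $(1-P)T_0$ is negligible. Indeed, truncate $u$ to $|n|\le\Lambda^{1/5}$, at negligible cost. A nonzero entry with output $|n|>\Lambda$ then has input $|n'|\ge\Lambda/2$, and $0<|n-n'|\le2\Lambda^{1/5}$ by (2.3). Thus (2.8) applies.

The operator $T_1P$ is also negligible. Its rank-one terms vanish. If $n'\in A_0$ and $n-n'\in A_\pm$, then $|Q(n)|\ge cL\Lambda^{-2}$, so the pair is remote. The harmonics of $V$ beyond $\Lambda$ are negligible by (2.9) and their exponential decay.

Hence $T_1T_0$ is negligible, and
$$\mathcal E'(u+w)=(1+T_1)(1+T_0)+\text{negligible}.\tag{3.6}$$
By (F2) and compactness, $(1+T_0)^{-1}$ is bounded. It remains to invert $1+T_1$.

Let
$$\mathcal L=\mathcal Z\cap(\mathbb Rp\cup\mathbb R\bar p),\qquad \mathcal B=\{n\in\mathcal Z\setminus\mathcal L:|n|\le L^5\},\qquad D=\gcd(l,j).$$
By (2.4), $Q(p)/D^2=Q(p/D)\ge c/\psi(L)$, so $D$ is moderate. In the operator to which $G_m$ is applied in $T_1$, delete the following entries:

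* those of $V_-$ with an endpoint on $\mathbb Rp$;
* those of $V_+$ with an endpoint on $\mathbb R\bar p$;
* those with both endpoints outside $\mathcal L$ and at least one outside $\mathcal B$.

Call the remaining operator $Z$.

Every deleted entry that comes from a harmonic $0<|\alpha|\le\Lambda$ is remote. This is clear for the third kind. An entry of the first kind joins $\tau p$ to $\tau p+\alpha\bar p$, with $|\tau|\ge1/D$. If $q_{\tau p}<L^{1/4}$, then $|\tau|\le CL^{1/8}$, and so $|Q(\tau p+\alpha\bar p)|\ge cL^2/D$. The second kind is symmetric. Higher harmonics are again handled by (2.9). Thus $T_1-G_mZ$ is negligible.

The operator $Z$ is uniformly bounded on $\ell^2$. It preserves $\ell^2(\mathcal L)$ and $\ell^2(\mathcal B)$, and vanishes on the other sites. We now invert $H=m-Q+Z$ on these two spaces.

**Step 3. The block $\mathcal L$.** A function odd in $x$ with frequencies in $\mathcal L$ has the form $\zeta(\theta_+)-\zeta(\theta_-)$, where $\zeta$ is $2\pi D$-periodic with mean zero. On $\zeta$, the operator $H$ acts as (3.2) with $d=Q(p)$, followed by removal of the mean. Decompose $\zeta$ into components satisfying
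$$\zeta(\theta+2\pi)=e^{2\pi\mathrm ia/D}\zeta(\theta),\qquad a=0,\dots,D-1.$$

For $a=0$, the inverse is uniformly bounded by Lemma 3.1(4) and the compactness of $I$.

For $a\ne0$ the finite-rank terms vanish, leaving Hill's operator $Q(p)\partial_\theta^2+m+V$. Differentiating (3.1) shows that $y'$ is a nonzero $2\pi$-periodic solution of the homogeneous equation. The monodromy matrix $\mathcal M$ has determinant one, so both of its eigenvalues equal $1$. Since $\mathcal M$ is bounded,
$$\|(\mathcal M-e^{2\pi\mathrm ia/D})^{-1}\|\le C|1-e^{2\pi\mathrm ia/D}|^{-2}\le CD^2.$$
Variation of constants gives an inverse of norm at most $CD^2$ in $L^2$. Hence $H$ has a moderate inverse on this block, for every $m\in I$.

**Step 4. The block $\mathcal B$.** Here $H(m)$ is the finite Hermitian matrix obtained by restricting $m-Q+V_++V_-$ to $\mathcal B$. Its spectrum is independent of $\varphi_{k+1}$, because a change of this phase is a translation in time.

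Fix $\delta_1>0$ with $\delta_1^2+\delta_1(m_0+2)<\omega^2$, and let
$$\mathcal S=\{n\in\mathcal B:|Q(n)-Q(p)|\le\delta_1\}.$$
No two sites of $\mathcal S$ differ by $2p$. To see this, suppose $r\pm p\in\mathcal S$, and let $Q(\cdot,\cdot)$ be the bilinear form of $Q$. Then $|Q(r)|\le\delta_1$ and $|Q(r,p)|\le\delta_1$. Therefore
$$\omega^2\det(r,p)^2=Q(r,p)^2-Q(r)Q(p)<\omega^2 .$$
The determinant is an integer, so it vanishes. Then $r\pm p\in\mathcal L$, a contradiction. Likewise no two sites of $\mathcal S$ differ by $2\bar p$. Thus the restrictions of $\cos2\theta_\pm$ to $\ell^2(\mathcal S)$ are zero.

Let $z$ be a unit eigenvector of $H(m)$ with eigenvalue in $[-\delta_0,\delta_0]$. Then $\|(Q-Q(p))z\|_{\ell^2}\le C\delta_0$, so the part of $z$ outside $\mathcal S$ has norm at most $C\delta_0/\delta_1$. By Lemma 3.1(3),
$$\partial_mH=1+2\cos2\theta_++2\cos2\theta_-+O(\delta_0).$$
It follows that
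$$(\partial_mH\,z,z)\ge1-C\delta_0/\delta_1-C\delta_0\ge\tfrac12$$
once $\delta_0$ is small. This smallness depends only on $\omega$ and $m_0$.

The ordered eigenvalues of $H(m)$ are continuous and piecewise analytic on $I$. We have shown that each has slope at least $\frac12$ while it lies in $[-\delta_0,\delta_0]$. For $\beta<\delta_0$, each therefore lies in $(-\beta,\beta)$ on a set of measure at most $4\beta$. By Weyl's inequality and Lemma 2.1(i), the number of eigenvalues that ever enter this interval is at most
$$\#\{n\in\mathcal B:q_n\le C\}\le C\psi(L)^{15}.$$
Take $\beta=\psi(L)^{-16}$. Let $M^+$ be the set of $m\in M$ for which no eigenvalue lies in $(-\beta,\beta)$. It is compact, and $\operatorname{Leb}(M\setminus M^+)\le C/\psi(L)\to0$. This proves conclusion 1.

**Step 5. The new family.** For $m\in M^+$, Steps 3 and 4 give a moderate bound for $H^{-1}$ on odd functions in $\ell^2(\mathcal L\cup\mathcal B)$.

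The norm of $G_m$ from this space to $X$ is also moderate, since its square is at most $C\sum_{\mathcal L\cup\mathcal B}\psi_n^{144}/q_n$. The sum over $\mathcal B$ is controlled by Lemma 2.1(i). The sum over $\mathcal L$ is at most
$$C\psi(L)^{144}\sum_{\tau\in D^{-1}\mathbb Z}\frac{\psi(1+|\tau|)^{144}}{1+\tau^2}\le CD\,\psi(L)^{144}.$$
Since $m\in\mathcal G$, we have
$$(1+G_mZ)^{-1}=1-G_m(1-ZH^{-1})Z,$$
and this has moderate norm on $X$. By (3.6), $\mathcal E'(u+w)$ has a moderate inverse for $m\in M^+$.

The $m$-derivative of $\mathcal E'(u+w)$ is moderate. So the inverse remains moderate on the $\rho$-neighbourhood $O^+$ of $M^+$, where $\rho=\psi(L)^{-C}$ with $C$ large. The second derivative of $\mathcal E$ is moderate on the unit ball about $u+w$. By (3.5) and the contraction principle, $\mathcal E$ has a unique zero
$$u^+=u+w+h$$
with $\|h\|\le\psi(L)^{-C'}$, for a suitable $C'$, and $\|h\|$ is negligible. The linearization at $u^+$ has a moderate inverse.

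By the implicit function theorem, $u^+$ is $C^3$ on $O^+\times\mathbb T^{k+1}$. Differentiating the equation shows that its first three $m$-derivatives are moderate. Condition (F3) holds for large $L$: the old scalar products change negligibly, and the new one differs negligibly from $\langle we'\rangle$. Thus $u^+$ is a family of order $k+1$. Conclusion 2 follows from Lemma 3.1(1).

**Step 6. The reduced function.** We claim that
$$E_0=F^+-F-J(m,Q(p))$$
is negligible on $O^+\times\mathbb T^{k+1}$. We may first replace $u^+$ by $u+w$. The terms $\langle u(m-Q)w\rangle$, $\langle fw\rangle$ and $\langle ue\rangle^2$ are negligible, because $w$ and $e$ have only frequencies $|n|\ge L$.

In the quartic term, truncate the three functions to $A_0,A_+,A_-$. If four frequencies from these sets add up to zero, then those from each set add up to zero separately. A mixed term therefore consists of two opposite pairs from different sets, and it vanishes by (2.3). The unmixed terms give $F+J(m,Q(p))$. This proves the claim.

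The derivative $\partial_m^3E_0$ is moderate. By interpolation, $\partial_mE_0$ and $\partial_m^2E_0$ are negligible on the $\rho/2$-neighbourhood of $M^+$. Choose a cutoff $\chi_1(m)$ supported in that neighbourhood, equal to $1$ near $M^+$, with $|\chi_1^{(a)}|\le C\rho^{-a}$. Then
$$E=\chi_1E_0+J(m,Q(p))-J(m,d)$$
satisfies conclusion 3 for large $L$. The last assertion of the lemma follows from (3.3). ∎

## 4. Proof of Theorem 1.1

Fix $\sigma$, and take $m_0>\sigma+1$ as in Lemma 2.3.

For any family, the function $m\mapsto\min_\varphi F(m,\varphi)$ is locally semiconcave. It is therefore differentiable outside a countable set. At a point of differentiability, all minimizers give the same value of $\partial_mF$. If that point lies in $M$, they give the same value of $\kappa$, by (3.3). Call $m\in M$ *regular* if it is such a point and is also a density point of $M$. Almost every point of $M$ is regular.

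We construct families $u_k$ of order $k$, with nested sets $M_k$ and regular points $m^{(k)}\in M_k$, such that
$$\Delta_k:=\kappa_k(m^{(k)},\varphi^{(k)})-\sigma>0,$$
where $\varphi^{(k)}$ minimizes $F_k(m^{(k)},\cdot)$. Start with $u_0$, $M_0=\mathcal G\cap[m_0-\frac12,m_0+\frac12]$ and $m^{(0)}=m_0$. Then $\Delta_0\ge m_0-1-\sigma>0$.

Given the $k$-th family, put $\mu_k=\min(\Delta_k/2,\delta_0)$. By Lemma 3.1(2) there is $d$ with
$$\mu(m^{(k)},d)=\mu_k,\qquad 0<m^{(k)}-d\le\mu_k/3 .$$
By regularity of $m^{(k)}$ and compactness of $\mathbb T^k$, there are a compact interval $I\subset(d,d+\mu_k)$ centred at $m^{(k)}$ and a number $0<\varepsilon<\mu_k/36$ with the following property. If $m\in I$ and $F_k(m,\varphi)\le\min F_k(m,\cdot)+2\varepsilon$, then
$$|\kappa_k(m,\varphi)-\sigma-\Delta_k|<\mu_k/6,\qquad|\mu(m,d)-\mu_k|<\mu_k/6.\tag{4.1}$$

Intersect $M_k$ with a smaller closed interval centred at $m^{(k)}$, and apply Lemma 3.2. Take $\varepsilon$ small enough that the resulting set $M_{k+1}$ has positive measure, and let $m^{(k+1)}$ be a regular point of it. If $(\varphi,\varphi_{k+1})$ minimizes $F_{k+1}(m^{(k+1)},\cdot)$, then $\varphi$ minimizes $F_k(m^{(k+1)},\cdot)$ up to $2\varepsilon$. So (4.1) and Lemma 3.2 give
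$$0<\Delta_k-\tfrac32\mu_k\le\Delta_{k+1}\le\Delta_k-\tfrac12\mu_k .$$
This completes the induction.

After finitely many steps $\mu_k=\Delta_k/2$, and from then on $\Delta_{k+1}\le\frac34\Delta_k$. Hence $\Delta_k\to0$ and $\sum_k\sqrt{\mu_k}<\infty$.

By (S), the function $U_k=u_k(m^{(k)},\varphi^{(k)})$ satisfies
$$(\sigma+\Delta_k-Q)U_k+U_k^3=f,\qquad 3\langle U_k^2\rangle=m^{(k)}-\sigma-\Delta_k.\tag{4.2}$$
For $k\ge i$, conclusion 2 of Lemma 3.2 shows that $U_k$ lies within uniform distance $C\sum_{a\ge i}\sqrt{\mu_a}$ of the compact set $u_i(M_i\times\mathbb T^i)$. So $(U_k)$ is totally bounded in $C(\mathbb T^2)$, and a subsequence converges uniformly to some $u$.

Passing to the limit in (4.2), we find that $u$ is a continuous solution of (2.1) with
$$3\langle u^2\rangle\ge m_0-1-\sigma .$$
Since $m_0$ can be arbitrarily large, the theorem follows. ∎

## 5. Application to classical solutions

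We now prove Theorem 1.2. Fix $m_0$ as in Lemma 2.3. Let $\Sigma$ be the set of all values of $\sigma$ that arise in (S) from a family of finite order. The corresponding solutions satisfy $3\langle u^2\rangle\ge m_0-1-\sigma$, and they have the asserted regularity by Lemma 2.4. It suffices to prove that $\Sigma$ contains almost every $\sigma<m_0-1$, because we can then let $m_0\to\infty$ along a sequence.

Let $\sigma_0<m_0-1$, so that $\sigma_0<\kappa_0(m_0)$. For every large integer $K$, Lemma 3.1(2) gives $d\in(m_0-\delta_0,m_0)$ with
$$K\mu(m_0,d)=\kappa_0(m_0)-\sigma_0 .$$
Put $F_*=F_0+KJ(\cdot,d)$. By (3.3), $F_*'(m_0)=-\sigma_0/6$. Since $\partial_m^2J\ge\frac12$, we can fix $K$ so large that $b:=\frac23F_*''(m_0)>0$.

Let $\eta>0$. For all sufficiently small $\rho\in(0,1)$, the interval $I=[m_0-\rho,m_0+\rho]$ lies in $(d,d+\delta_0)$ and satisfies
$$b\le F_*''\le2b\ \text{ on }I,\qquad\operatorname{Leb}(I\setminus\mathcal G)<\eta\rho .$$
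Start from the family of order $0$ and apply Lemma 3.2 $K$ times, with this $d$ and with sufficiently small errors. We obtain a family of order $K$ whose set $M$ satisfies $\operatorname{Leb}(I\setminus M)<2\eta\rho$. Near $M\times\mathbb T^K$, its function $F$ coincides with
$$\widetilde F=F_*+E,\qquad E\in C^2(I\times\mathbb T^K),\qquad|\partial_mE|,\ |\partial_m^2E|\le b\rho/4 .$$

For $|\sigma-\sigma_0|\le b\rho$, minimize $\widetilde F(m,\varphi)+\sigma m/6$ over $I\times\mathbb T^K$. Its $m$-derivative is negative at the left endpoint of $I$ and positive at the right endpoint. So a minimizer $(m(\sigma),\varphi(\sigma))$ has $m(\sigma)$ in the interior of $I$. If $m(\sigma)\in M$, then (3.3) gives $\kappa=\sigma$ at the minimizer, and $\sigma\in\Sigma$ by (S).

It remains to bound the set of $\sigma$ for which $m(\sigma)\notin M$. Let $g(m)=\min_\varphi\widetilde F(m,\varphi)$. The function $g(m)-\frac32bm^2$ is concave. Hence $g$ is differentiable at each $m(\sigma)$, with $g'(m(\sigma))=-\sigma/6$. If $\sigma'<\sigma$, comparing the two minima gives $m(\sigma')\ge m(\sigma)$. Concavity then gives
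$$\frac{\sigma-\sigma'}6=g'(m(\sigma'))-g'(m(\sigma))\le3b\,\big(m(\sigma')-m(\sigma)\big).$$
Thus $\sigma$ is an $18b$-Lipschitz function of $m(\sigma)$. It follows that $[\sigma_0-b\rho,\sigma_0+b\rho]\setminus\Sigma$ has outer measure at most $36b\eta\rho$.

Since $\eta$ is arbitrary, the complement of $\Sigma$ has outer density zero at every $\sigma_0<m_0-1$. By the Lebesgue density theorem, its intersection with $(-\infty,m_0-1)$ is a null set. ∎
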